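# The branching law for L-packets of Arthur type of p-adic classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which pairs of representations in L-packets of Arthur type of p-adic classical groups have a Bessel or Fourier–Jacobi model. The answer is the relevance condition of Gan, Gross and Prasad with one explicit correction. As a consequence, their conjecture that a distinguished pair of Arthur type lies in some relevant Arthur packet fails for the split pair SO₁₀ × SO₉.

## 1. Introduction

### The problem

Let $F$ be a non-archimedean local field of characteristic 0, and let $E$ be $F$ or a quadratic extension of $F$. For a quadratic or Hermitian space $V$, put $G(V)=\mathrm O(V)$ or $\mathrm U(V)$. Fix a nondegenerate line $L$, and consider spaces $V,V'$ with $V$ in the Witt tower of $V'\oplus L$. Either space may be the larger one. For irreducible representations $\pi$ of $G(V)$ and $\sigma$ of $G(V')$, let $m(\pi,\sigma)$ be the dimension of the space of Bessel functionals on $\pi\boxtimes\sigma^\vee$.

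Let $\mathcal D$ be the set of bounded irreducible representations $\delta=\rho\boxtimes S_a$ of $W_E\times \mathrm{SL}_2(\mathbb C)$. We identify them with unitary discrete series of general linear groups. Put
$$\nu=|\det|_E,\qquad \delta_s=\delta\nu^s,\qquad \delta^\pm=\rho\boxtimes S_{a\pm1}\quad(S_0=0).$$
A star denotes the conjugate dual, and "self-dual" means $\delta^*=\delta$.

An A-parameter $M=\bigoplus\delta\boxtimes S_b$ gives the L-parameter *of Arthur type*
$$\phi=\bigoplus\big(\delta_{(b-1)/2}+\delta_{(b-3)/2}+\dots+\delta_{(1-b)/2}\big).$$
Write $\phi(\delta,s)$ for the multiplicity of $\delta_s$ in $\phi$.

Let $M,N$ be A-parameters for $G(V),G(V')$, with L-parameters $\phi,\phi'$. The pair $(M,N)$ is *relevant* exactly when
$$\phi(\delta,s)\le\phi'(\delta,s-\tfrac12)\quad\text{and}\quad \phi'(\delta,s)\le\phi(\delta,s-\tfrac12)\qquad(\delta\in\mathcal D,\ s\ge\tfrac12).$$
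Indeed, the two differences are the multiplicities of $\delta$ in the terms $N^-_{2s-1}$ and $M^-_{2s-1}$ of [GGP20, §3].

The root number recipe of [GGP12] selects one pair $(\pi,\sigma)$ in the Vogan L-packets of $\phi,\phi'$. We call it the *GGP pair*. For orthogonal groups it is defined up to twisting both members by $\det$, which does not affect any multiplicity.

Gan, Gross and Prasad [GGP20] made two local conjectures for classical groups.

* **Conjecture 6.1.** A pair in these L-packets has $m(\pi,\sigma)\ne0$ if and only if it is the GGP pair and $(M,N)$ is relevant. They expect the same for Fourier–Jacobi models.
* **Conjecture 7.1.** If $\pi,\sigma$ lie in A-packets and $m(\pi,\sigma)\neq0$, then they lie in the A-packets of some relevant pair.

### Previous results

The generic case is due to Waldspurger, Mœglin–Waldspurger, Beuzart-Plessis, Gan–Ichino and Atobe [Wa, MW12, BP, GI, At]. Haan [Ha] treated the non-tempered packets of $\mathrm U(3)$ using theta lifts and a see-saw identity. Haan–Kwon [HK] treat other special families globally. The analogue for $\mathrm{GL}_n$ is a theorem of Gurevich and Chan [Gu, Ch].

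The best general result for classical groups is that of Chen, Chong and Wang [CCW], who assume several expected properties of A-packets. In the Bessel case they prove that relevance is sufficient, and that it is necessary for co-tempered parameters and in some further special cases. They also show that necessity can fail, for example for the trivial representations of $\mathrm U(3)$ and the compact $\mathrm U(2)$, and they propose modified conjectures. That example is consistent with Conjecture 7.1.

This leaves the exact criterion open. I also know of no general non-generic result for Fourier–Jacobi models.

### New results

**Definition.** Let $\mathcal E=\{\delta:\phi(\delta,1)>\phi'(\delta,\frac12)\}$. Write $\phi\prec\phi'$ if the following hold.

1. $\phi(\delta,s)\le\phi'(\delta,s-\frac12)$ for all $\delta$ and all $s\ge\frac32$.
2. Every $\delta\in\mathcal E$ is self-dual and satisfies $\phi(\delta,0)=\phi(\delta,1)=\phi'(\delta,\frac12)+1$.
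3. $\phi(\delta,\frac12)+\#(\mathcal E\cap\{\delta^+,\delta^-\})\le\phi'(\delta,0)$ for all $\delta$.

Thus, under condition 2, one missing copy of $\delta_{1/2}$ may be replaced by $\delta^++\delta^-$. Relevance says that $\phi\prec\phi'$ and $\phi'\prec\phi$, with both sets $\mathcal E$ empty.

**Theorem A.** *Let $\pi,\sigma$ have L-parameters $\phi,\phi'$ of Arthur type. Then $m(\pi,\sigma)\ne0$ if and only if $(\pi,\sigma)$ is the GGP pair, $\phi\prec\phi'$ and $\phi'\prec\phi$.*

**Theorem B.** *The same statement holds for Fourier–Jacobi models of symplectic–metaplectic and unitary groups, in every corank, with parameters normalized as in §7. In particular, relevance implies the existence of a unique distinguished pair.*

**Theorem C.** *For every $F$, Conjecture 7.1 is false for the split pair $\mathrm{SO}_{10}\times\mathrm{SO}_9$.*

We use the standing framework of [GGP20]: the local Langlands correspondence for all pure inner forms, and the unitarity of L-packets of Arthur type. These are stated in §2. Theorems A and B use no other property of A-packets.

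### Method

Haan's idea is to realize a non-tempered representation as a theta lift and move its branching problem across a see-saw. This proves Theorem B. We lift both representations far up their towers, as [CCZ] do over $\mathbb R$, and match the towers by an argument from [GI].

Haan's computation also explains the correction. His lifts have parameters containing either $\chi\boxtimes S_1\boxtimes S_2$ or $\chi\boxtimes S_2\boxtimes S_1$, and the see-saw treats the two alike. For general $\delta$, the operation $\pi\mapsto\pi^\sharp$ of §5 takes over this role.

The use of Mackey theory follows [MW12] and [Ch]. Excluding constituents by root numbers is also used in [CCW].

## 2. Preliminaries

Representations have finite length unless stated otherwise. We write $\times,\rtimes$ for normalized parabolic induction, $\lambda^k$ for a $k$-fold product, and $r_d$ for the Jacquet functor with general linear factor $\mathrm{GL}_d(E)$.

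An irreducible $\pi$ has L-parameter $\phi_\pi$ and standard module $I(\pi)=\tau\rtimes\pi_0$. Here $\pi_0$ is tempered and $\tau$ is a product of factors $\delta_s$ with non-increasing exponents $s>0$. A self-dual $\delta$ has *good parity* for a parameter if it has the same sign as that parameter. Parameters on the two towers have opposite signs.

Let $u_b(\delta)$ be the Speh representation with A-parameter $\delta\boxtimes S_b$. An *upper part* of a segment $[x,y]$ is a segment $[z,y]$ with $z\geq x$, possibly empty.

### Quoted results

**(G1)** [Z] The product $\delta_s\times\delta'_t$ is irreducible if $|s-t|<1$, or if $|s-t|=1$ and $\delta\neq\delta'$. The product $\delta_{1/2}\times\delta_{-1/2}$ has quotient $u_2(\delta)$, with kernel $\delta^+\times\delta^-$.

**(G2)** [MW89, I.9] A product of representations $u_b(\delta)\nu^s$, with varying $b,\delta,s$, is irreducible if the exponents $s$ differ pairwise by less than 1. The factors of an irreducible product commute.

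**(G3)** [Z, LM] The nonzero Bernstein–Zelevinsky derivatives of $\delta$ are its upper parts. Those of $u_2(\delta)$ are subquotients of $\Delta\times\delta_{-1/2}$, where $\Delta$ is an upper part of $\delta_{1/2}$. The last one is $\delta_{-1/2}$.

**(G4)** [MW89, I.1–I.4] The normalized intertwining operator $\delta_1\times\delta_s\to\delta_s\times\delta_1$ is holomorphic at $s=0$, with image $u_2(\delta)\nu^{1/2}$. Its inverse becomes holomorphic after division by $L(s,\delta\times\delta^\vee)$, so it has at most a simple pole at $s=0$.

**(L1)** The Langlands correspondence respects the Langlands classification, and infinitesimal characters respect parabolic induction. For tempered $\pi$, the representation $\delta\rtimes\pi$ is a sum of inequivalent tempered representations with parameter $\phi_\pi+\delta+\delta^*$, and every representation with such a parameter arises in this way. There are two summands if $\delta$ has good parity and $\delta\not\subset\phi_\pi$, and one otherwise. See [Ar, Mok, KMSW, Mou] and [AG, Appendix B].

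**(L2)** [Ta, §5] Let $\lambda,Z$ be irreducible, and let $\lambda_0$ be the product of the exponent-zero factors of the standard module $I(\lambda)$. Every irreducible $\pi$ with
$$\phi_\pi=\phi_Z+\phi_\lambda+\phi_\lambda^*,\qquad \pi_0\subset\lambda_0\rtimes Z_0$$
occurs in $\lambda\rtimes Z$, and occurs only once in $I(\lambda)\rtimes I(Z)$. We call it a *Langlands constituent*.

**(L3)** [AG, Lemma 2.2] For irreducible $\lambda,Z,\pi$, the representation $\pi$ is a quotient of $\lambda\rtimes Z$ if and only if it embeds in $\lambda^*\rtimes Z$. The two induced representations have the same constituents.

**(U)** If $\phi_\pi$ is of Arthur type, then $\pi$ lies in the corresponding A-packet and is unitary. Hence $u_b(\delta)\rtimes\pi$ is semisimple. See [Ar, Proposition 7.4.1] and [Mok] for quasi-split groups. For the other pure inner forms we take this as part of the framework, as [GGP20, CCW] do; see also [MR].

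**(T)** [Wa, BP]; see [AG, Appendix C] for full orthogonal groups. For tempered parameters, $m(\pi,\sigma)$ is 1 for the GGP pair and 0 otherwise. For the GGP pair, the component group character of $\sigma^\vee$ at a good-parity summand $\delta^\vee$ equals $\epsilon(\frac12,\delta^\vee\otimes\phi_\pi,\psi)$, times a factor depending only on $\delta$, the spaces and $\pi(-1)$.

### Exponents

For an irreducible representation $\lambda$ of $\mathrm{GL}_d(E)$ with $d\geq1$, let $e(\lambda)$ be the real number for which $\lambda\nu^{-e(\lambda)}$ has unitary central character. For an irreducible representation $\pi$ of a classical group, let $e(\pi)$ be the largest exponent in $I(\pi)$, or 0 if $\pi$ is tempered. In general, $e(X)$ is the maximum over the constituents of $X$.

**Lemma 2.1.** *Let $s\ge0$.*

*(a) We have $e(X)\le s$ if and only if $e(\lambda)\le s$ for every constituent $\lambda^*\boxtimes Z$ of every $r_d(X)$, $d\geq 1$. Moreover, $e(I(\pi))=e(\pi)$.*

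*(b) Suppose that $e(\pi)\le s$, that $\tau$ is irreducible and tempered, and that $(\tau\nu^s)^*\boxtimes Z$ occurs in $r_d(I(\pi))$. If $s>0$, then $\phi_\pi\supset\tau\nu^s$. If $s=0$, then $Z$ is tempered and $\phi_\pi=\phi_Z+\tau+\tau^*$.*

*Proof.* Suppose $e(\pi)\le s$. By the geometric lemma, each general linear factor in $r_d(I(\pi))$ is a constituent of a product of the following pieces:

* upper parts of the factors $\delta_t$ of $I(\pi)$;
* upper parts of their duals $(\delta_t)^*$;
* a general linear factor of a Jacquet module of $\pi_0$.

The last piece has exponent $\ge0$ by Casselman's criterion. So all pieces have exponent $\ge-s$. For $s>0$, equality holds only for a whole factor $(\delta_s)^*$. This gives the bound in (a), and gives (b) for $s>0$. The converse in (a) follows from (L3), and then $e(I(\pi))=e(\pi)$.

For $s=0$, part (a) and transitivity of Jacquet functors show that $Z$ is tempered. A tempered parameter is determined by its infinitesimal character, which gives the formula. ∎

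For a finite set $\mathcal S\subset\mathcal D$ of self-dual elements, put $\tau_{\mathcal S}=\prod_{\delta\in\mathcal S}\delta$.

**Lemma 2.2.** *Let $X$ be a constituent of the standard module $\tau_{\mathcal S}\nu^{1/2}\rtimes\pi_0$. Then, for some $\mathcal J\subset\mathcal S$,*
$$I(X)=\tau_{\mathcal S\setminus\mathcal J}\nu^{1/2}\rtimes X_0,\qquad \phi_{X_0}=\phi_{\pi_0}+\sum_{\delta\in\mathcal J}(\delta^++\delta^-).$$
*The set $\mathcal J$ is empty only for the Langlands quotient.*

*Proof.* The exponents of $X$ are half-integers, by its infinitesimal character, and they are at most $\frac12$. Lemma 2.1(b) gives the form of $I(X)$, and the infinitesimal character gives $\phi_{X_0}$. The last assertion is part of the Langlands classification. ∎

## 3. Mackey theory

For $X,Y$ of finite length on opposite towers, let $m(X,Y)$ be the dimension of the space of Bessel functionals on $X\boxtimes Y^{\rm MVW}$. Here MVW is the covariant involution that sends irreducible representations to their contragredients. Applying it to both factors gives $m(X,Y)=m(Y,X)$.

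For a representation $\lambda$ of $\mathrm{GL}_d(E)$, let $D_\lambda Y$ be the space of $\mathrm{GL}_d(E)$-coinvariants of $(\lambda^*)^\vee\otimes r_d(Y)$. Thus
$$\operatorname{Hom}(D_\lambda Y,Z)=\operatorname{Hom}(Y,\lambda^*\rtimes Z).$$

The next lemma is the usual orbit analysis of [GGP12, §15] and [MW12, §1].

**Lemma 3.1.** *Let $\tau$ be a representation of $\mathrm{GL}_d(E)$, with derivatives $\tau^{(j)}$. Put $\tau^{[j]}=\tau^{(j)}\nu^{1/2}$ and $m_j=m(X,D_{\tau^{[j]}}Y)$, so that $m_d=\dim\tau^{(d)}\cdot m(X,Y)$. Then*
$$m_0\le m(\tau\rtimes X,Y)\le\sum_{j=0}^d m_j .$$
*Call $j$ active if some constituent of $(\tau^{[j]})^*$ has the same central character as a general linear factor of $r_{d-j}(Y)$. If no index other than $j$ is active, then $m(\tau\rtimes X,Y)=m_j$.*

*Proof.* First suppose that the space $U'$ of $Y$ has codimension one in the space $U$ of $\tau\rtimes X$. By Witt's theorem, $G(U')$ has at most two orbits on the isotropic $d$-subspaces of $U$.

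The closed orbit consists of the subspaces contained in $U'$. It gives a quotient induced from $\tau^{[0]}$ and the restriction of $X$. The stabilizer of a point of the open orbit acts on $\tau$ through the mirabolic subgroup. The Bernstein–Zelevinsky filtration therefore gives layers $\tau^{[j]}\rtimes B_j(X)$ for $1\le j\le d$, where $B_j(X)$ is compactly induced from $X$ and the Bessel character.

By Frobenius reciprocity, layer $j$ carries $m_j$ independent invariant pairings with $Y^{\rm MVW}$. If $j$ is not active, the corresponding Ext groups vanish in all degrees, because the centre of $\mathrm{GL}_{d-j}(E)$ acts on the two sides with different characters. This proves the lemma in codimension one.

Take $\tau$ to be a product of unitary characters in general position. Only $j=d$ is active, so inducing the smaller member by such characters, until it is larger by one dimension, preserves $m$. It follows that
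$$m(\chi\rtimes X,Y)=m(X,Y)$$
for general $\chi$ when $X$ is the smaller member. If $X$ is the larger member, first enlarge $Y$ in this way until it exceeds $X$ by one dimension. This changes neither side, so the equality always holds.

Characters in general position commute with $\tau$ and with the functors $D_{\tau^{[j]}}$, and they create no active indices. Inducing $X$ and $Y$ by them therefore reduces the lemma to codimension one. ∎

**Corollary 3.2.**

* **(R)** *If $e(Y)<s+\frac12$, then $m(\delta_s\rtimes X,Y)=m(X,Y)$.*
* **(A)** *If $m(X,Y)\ne0$, then $m(\delta_s\rtimes X,Y)\ne0$ for every $s$.*
* **(C)** *Let $\lambda,Z$ be irreducible, and let $Y$ be an irreducible quotient of $\lambda\nu^{1/2}\rtimes Z$. If $m(X,Z)\neq0$, then $m(\lambda\rtimes X,Y)\ne0$.*
* **(S)** *We have $m(I(\pi),I(\sigma))=m(\pi_0,\sigma_0)\le1$. Moreover, $m(\pi,\sigma)\ne0$ if and only if both $m(\pi,I(\sigma))$ and $m(I(\pi),\sigma)$ are nonzero.*

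*Proof.* For (R), only $j=d$ is active, by (G3) and Lemma 2.1.

For (A), reduce to codimension one as above and let $s$ vary. The invariant pairings are dual to the fibres of a module of coinvariants over $\mathbb C[q_E^{\pm s}]$. This module is finitely generated. Indeed, for this spherical pair of finite multiplicity, the $K$-invariant test functions on the homogeneous space form a finitely generated module over the Hecke algebra of each compact open subgroup $K$ [AAG]. By Lemma 3.1, all but finitely many fibres have dimension $m(X,Y)$. Hence no fibre is zero.

For (C), fact (L3) gives a surjection $D_{\lambda\nu^{1/2}}Y\to Z$, so $m_0\neq0$.

For (S), use (R) repeatedly to remove a factor of largest exponent. There is then at most one functional on the two standard modules, up to a scalar. If it kills the kernel of the Langlands quotient map in each variable separately, it descends to the irreducible pair. ∎

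The equality in (S) goes back to [MW12]. It shows that only the GGP pair can be distinguished.

**Lemma 3.3 (signs).** *Let $\pi,\sigma$ be tempered with $m(\pi,\sigma)\ne0$. Let $\mathcal J$ be a nonempty set of good-parity summands of $\phi_\sigma$. Let $T$ be tempered, on the same group and with the same value at $-1$ as $\tau_{\mathcal J}\rtimes\pi$, and suppose that*
$$\phi_T=\phi_\pi+\sum_{\delta\in\mathcal J}(\delta^++\delta^-).$$
*Then $m(T,\sigma)=0$.*

*Proof.* For a self-dual representation $R$ of $W_E$, the root numbers satisfy
$$\epsilon\big(R\boxtimes(S_a\otimes S_b)\big)=\epsilon(R)^{ab}\det(-\mathrm{Fr}\mid R^I)^{ab-\min(a,b)} .$$
The eigenvalues of Frobenius on the inertia invariants $R^I$ are stable under inversion, so the determinant is $(-1)^{\dim R^{W_E}}$. For self-dual $\delta,\kappa\in\mathcal D$, this gives
$$\frac{\epsilon(\kappa^\vee\otimes(\delta^++\delta^-))}{\epsilon(\kappa^\vee\otimes2\delta)}=\begin{cases}-1&\kappa=\delta,\\ 1&\kappa\ne\delta.\end{cases}\tag{1}$$
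By (R), some summand of $\tau_{\mathcal J}\rtimes\pi$ pairs with $\sigma$. By (T) and (1), pairing with $T$ would require the opposite value of the character of $\sigma$ at each $\kappa\in\mathcal J$. ∎

**Lemma 3.4 (doubling).** *Let $b\in\{1,2\}$. Suppose that $\phi_{\bar\pi}$ is of Arthur type, $e(\bar\pi)\le b/2$ and $m(\bar\pi,Y)\neq0$. Then $m(\pi,u_b(\delta)\rtimes Y)\ne0$ for every Langlands constituent $\pi$ of $u_{b+1}(\delta)\rtimes\bar\pi$.*

*Proof.* Put $\lambda=u_b(\delta)\nu^{1/2}$ and $K=\delta^*\nu^{b/2}\rtimes\bar\pi$. Since $u_{b+1}(\delta)$ is a quotient of $\lambda\times\delta_{-b/2}$, fact (U) gives
$$\pi\hookrightarrow u_{b+1}(\delta)^*\rtimes\bar\pi\hookrightarrow\lambda^*\rtimes K .$$
The representation $K$ is a quotient of a standard module, so it has a unique maximal proper submodule $K'$. By (L2), $\pi$ occurs once in $\lambda^*\rtimes K$, and it occurs in $\lambda^*\rtimes(K/K')$. So it does not embed in $\lambda^*\rtimes K'$, and the map $D_\lambda\pi\to K$ is surjective.

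Now $m(K,Y)\ne0$ by (A), and the lower bound in Lemma 3.1 finishes the proof. ∎

## 4. Exponent one half

**Lemma 4.1.** *Let $\pi_0,\sigma$ be tempered, and let $\delta\not\subset\phi_\sigma$ have good parity for $\phi_\sigma$. Then the Langlands quotient of $\delta_{1/2}\rtimes\pi_0$ does not pair with $\sigma$.*

*Proof.* For tempered $T$, let $P_k(T)$ be the Langlands quotient of $\delta_{1/2}^k\rtimes T$. Put $P_k=P_k(\pi_0)$ and $u=u_2(\delta)$. Suppose that $m(P_1,\sigma)\neq0$, so that $m(\pi_0,\sigma)=1$.

*Step 1: a forced summand.* By (L1) and (R), the representation $\delta\rtimes\sigma$ has two summands, and one of them, say $\sigma'$, satisfies $m(\pi_0,\sigma')=0$. By the geometric lemma and Lemma 2.1(b), the only terms $\delta\boxtimes Z$ in the Jacquet module of $\delta\rtimes\sigma$ are two copies of $\delta\boxtimes\sigma$. Each summand contains one, so $D_\delta\sigma'=\sigma$. Lemma 3.1 and (G3) now give
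$$m(u\rtimes X,\sigma')=m(X,\sigma)\quad\text{for all }X. \tag{2}$$

For $k=0,1$, the representation $u\rtimes P_k$ is semisimple. By (G2), it is a quotient of $\delta_{1/2}^{k+1}\times\delta_{-1/2}\rtimes\pi_0$. By Lemma 2.2 and (L2), it therefore consists of one copy of $P_{k+2}$ and of representations $P_{k+1}(T)$, where $T$ is a tempered constituent of $\delta_{1/2}\rtimes\pi_0$.

By (S), $m(P_3,\sigma')=0$. So (2) provides a summand $P_2(T)$ of $u\rtimes P_1$ that pairs with $\sigma'$. By (R), $P_1(T)$ also pairs with $\sigma'$. Since $m(u\rtimes\pi_0,\sigma')=1$, the representation $P_1(T)$ occurs at most once in $u\rtimes\pi_0$.

*Step 2: a Jacquet module count.* On the Grothendieck group of representations with $e\le\frac12$, define $\partial X=\sum Z$, summed over the constituents $\delta_{-1/2}\boxtimes Z$ of the Jacquet module of $X$. By Lemma 2.1 and its proof, $\partial$ preserves the condition $e\le\frac12$, commutes with induction by tempered representations, and satisfies
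$$\partial(\delta_{1/2}\rtimes X)=X+\delta_{1/2}\rtimes\partial X .$$
Together with (G1), this gives
$$\partial(u\rtimes X)=2\,\delta_{1/2}\rtimes X+u\rtimes\partial X .$$

For tempered $T'$ we have $\partial^k(\delta_{1/2}^k\rtimes T')=k!\,T'$. By (L3), all of this comes from the constituent $P_k(T')$. Since $\partial P_3\le3\,\delta_{1/2}^2\rtimes\pi_0$ and $\partial^3P_3=6\pi_0$, we conclude that $\partial P_3\ge3P_2$.

Let $a\ge1$ be the multiplicity of $T$ in $\delta_{1/2}\rtimes\pi_0$. Then $[\partial(u\rtimes\pi_0):T]=2a$, so Step 1 gives $[\partial P_2:T]\ge2a-1$. On the other hand,
$$\partial^2(u\rtimes P_1)=2P_1+4\,\delta_{1/2}\rtimes\pi_0,\qquad u\rtimes P_1\ge P_3+P_2(T).$$
Comparing multiplicities of $T$ gives $4a\ge3(2a-1)+2$. This is impossible for $a\geq1$. ∎

**Proposition 4.2.** *Let $(\pi,\sigma)$ be the GGP pair for $\phi,\phi'$, where $\phi$ is of Arthur type, $e(\pi)\le\frac12$ and $\sigma$ is tempered. Then $m(\pi,\sigma)\ne0$ if and only if $\phi(\delta,\frac12)\le\phi'(\delta,0)$ for all $\delta$.*

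*Proof.* We use induction on $\dim\phi$. Suppose first that $M=\bar M+(\delta+\delta^*)\boxtimes S_2$ for some $\delta$.

By (L2) and (U), $\pi$ is a summand of $u_2(\delta)\rtimes\bar\pi$, with $\bar\pi$ in the L-packet attached to $\bar M$. If $m(\pi,\sigma)\ne0$, then Lemma 3.1 and (G3) give $m(\bar\pi,D_\delta\sigma)\neq0$. By Lemma 2.1(b), $\bar\pi$ pairs with a tempered representation of parameter $\phi'-\delta-\delta^*$. Induction gives the inequalities.

Conversely, if the inequalities hold, induction gives a distinguished pair for $\bar M$ and $\phi'-\delta-\delta^*$. Lemma 3.4 with $b=1$ gives one for $\phi,\phi'$, and it is the GGP pair by (S).

In the remaining case $I(\pi)=\tau_{\mathcal S}\nu^{1/2}\rtimes\pi_0$, where $\mathcal S$ is a set of elements of good parity for $\phi'$. If $m(\pi,\sigma)\ne0$, use (R) to remove all factors except a given $\delta_{1/2}$. Lemma 4.1 then shows that $\delta\subset\phi'$.

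Conversely, suppose that every $\delta\in\mathcal S$ occurs in $\phi'$. By (S), some constituent $X$ of $I(\pi)$ pairs with $\sigma$, and then $m(X_0,\sigma)\ne0$. Lemmas 2.2 and 3.3 force $X=\pi$. ∎

## 5. Exponent one

In this section $\pi$ is irreducible with $e(\pi)\le1$. Fix $\delta$ and put
$$k=\phi_\pi(\delta,1),\qquad p=\phi_\pi(\delta,0),\qquad \zeta=u_2(\delta)\nu^{1/2},\qquad \gamma=(\delta^+\times\delta^-)\nu^{1/2}.$$
By (G1), there is an exact sequence
$$0\to\zeta\to\delta\times\delta_1\to\gamma\to0. \tag{3}$$

Write $I(\pi)=\delta_1^k\times\tau\rtimes\pi_0$. Its general linear factors commute with each other, and those of $\tau$ also commute with $\delta$. For $k\ge1$, define irreducible representations $\pi^\flat$ and $\pi^\sharp$ by
$$I(\pi^\flat)=\delta_1^{k-1}\times\tau\rtimes\pi_0,\qquad I(\pi^\sharp)\cong\gamma\rtimes I(\pi^\flat).$$

**Lemma 5.1.**

*(a) If $\phi_\pi\supset k(\delta+\delta^*)$, then $\pi$ is a quotient of $\zeta^k\rtimes Z$ for an irreducible $Z$ with $I(Z)=\tau\rtimes Z_0$.*

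*(b) Let $\delta$ be self-dual. Every irreducible quotient of $\delta\rtimes\pi$ either has parameter $\phi_\pi+2\delta$ or is $\pi^\sharp$. If $k\geq1$, every irreducible quotient of $\zeta\rtimes\pi^\flat$ has parameter $\phi_\pi+2\delta$, and $\pi^\sharp$ is the unique irreducible quotient of $\gamma\rtimes\pi^\flat$.*

*Proof.* (a) Choose $Z_0$ with $\pi_0\subset\delta^k\rtimes Z_0$. Then $\pi$ is a quotient of $\delta_1^k\times\delta^k\rtimes I(Z)$. By (L2), it occurs there once, and it occurs in the quotient $\zeta^k\rtimes Z$. So the map to $\pi$ factors through that quotient.

(b) For $k=0$, commute $\delta$ past $\tau$. For $k\ge1$, fact (G2) lets us commute $\zeta$ past $\delta_1^{k-1}$. Hence $\zeta\rtimes\pi^\flat$ is a quotient of $\delta_1^k\times\tau\times\delta\rtimes\pi_0$, which is a sum of standard modules with parameter $\phi_\pi+2\delta$. Also, $\gamma\rtimes\pi^\flat$ is a quotient of $I(\pi^\sharp)$. Since $\delta\rtimes\pi$ is a quotient of $\delta\times\delta_1\rtimes\pi^\flat$, the first claim follows from (3). ∎

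**Lemma 5.2.** *Let $\phi_\pi$ be of Arthur type, and let $\delta$ be self-dual. Suppose that $p>k$, or that $\delta$ does not have good parity for $\phi_\pi$. Then every summand of $\delta\rtimes\pi$ has parameter $\phi_\pi+2\delta$.*

*Proof.* We may assume $k\geq1$. Call $X$ *scalar* if some meromorphic multiple of the standard intertwining operator $\delta_s\rtimes X\to\delta_{-s}\rtimes X$ is holomorphic at $s=0$, with value the identity.

This property passes to subquotients, and it holds whenever $\delta\rtimes X$ is irreducible. It also passes from $X$ to $\lambda\rtimes X$ when $\delta\times\lambda$ is irreducible. Indeed, the new operator is proportional to $R(-s)^{-1}C(s)R(s)$. Here $C(s)$ is induced from the old operator, and $R(s):\delta_s\times\lambda\to\lambda\times\delta_s$ is holomorphic and invertible near 0.

*Step 1: $\pi$ and $\pi^\flat$ are scalar.* By (L2), each is a constituent of some $\tau\times u_3(\delta)^j\rtimes X$, where $I(X)=\delta_1^{i}\rtimes X_0$, $i\in\{0,1\}$ and $\phi_X(\delta,0)=p-2j$. So it suffices to show that $X$ is scalar.

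If $i=0$, then $\delta\rtimes X$ is irreducible by (L1).

If $i=1$, then $p-2j\geq2$. (In bad parity, this holds because $p$ is even and $p\ge k$.) By Lemma 5.1(a), $X$ is a quotient of $\zeta\rtimes Z$ with $Z$ tempered, and $\delta\times\zeta$ is irreducible by (G2). In bad parity $Z$ is scalar, and hence so is $X$.

In good parity $\phi_X$ is of Arthur type, so $\delta\rtimes X$ is semisimple. It is a quotient of $\zeta\times\delta\rtimes Z$, hence of $\delta_1\times\delta^2\rtimes Z$. So all its summands are Langlands constituents. There is only one, since $\delta\rtimes X_0$ is irreducible. Thus $X$ is scalar.

*Step 2: the operator on $\delta\times\delta_1\rtimes\pi^\flat$.* Let $B(s)$ be the operator in (G4), and put $A(s)=sB(s)^{-1}$. Both are holomorphic at 0. Use the same letters for the operators induced with $\pi^\flat$, realized on fixed vector spaces. Let
$$C(s):\delta_1\times\delta_s\rtimes\pi^\flat\to\delta_1\times\delta_{-s}\rtimes\pi^\flat,\qquad C(0)=1,$$
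be the operator supplied by Step 1.

At $s=0$ we have $AB=BA=0$ and $B'A+BA'=1$. Therefore $Q(s)=s^{-1}B(-s)C(s)A(s)$ is holomorphic at 0, with
$$Q(0)=-B'A+BC'A+BA'.$$
The operator $A(0)$ kills the submodule $\operatorname{im}B(0)=\zeta\rtimes\pi^\flat$. Hence $Q(0)$ acts by $+1$ on this submodule, and by $-1$ on the quotient $\gamma\rtimes\pi^\flat$.

Now $Q(s)$ is a multiple of the standard intertwining operator for $\delta_s\rtimes(\delta_1\rtimes\pi^\flat)$, so it descends to $\delta_s\rtimes\pi$. By Step 1, $Q(0)$ acts on $\delta\rtimes\pi$ by a scalar. Thus $\delta\rtimes\pi$ is a quotient of $\zeta\rtimes\pi^\flat$ or of $\gamma\rtimes\pi^\flat$.

By (L2) and (U), $\delta\rtimes\pi$ has a summand with parameter $\phi_\pi+2\delta$. Lemma 5.1(b) therefore excludes the second alternative, and gives the result in the first. ∎

## 6. Proof of Theorem A

### Necessity

**Lemma 6.1.** *Let $s\ge1$ be a half-integer. Suppose that $\phi_\pi$ is of Arthur type, $e(\pi)\le s$, $e(\sigma)\le s-\frac12$ and $m(\pi,\sigma)\ne0$. Then*
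$$\phi_\pi(\delta,s)\le\phi_\sigma(\delta,s-\tfrac12),$$
*except possibly when $s=1$, $\delta$ has good parity for $\phi_\pi$, and $\phi_\pi(\delta,1)=\phi_\pi(\delta,0)$.*

*Proof.* Let $k=\phi_\pi(\delta,s)\geq 1$ and $\Lambda=(u_2(\delta)\nu^{s-1/2})^k$. By (G3) and the Leibniz rule, every constituent of every $\Lambda^{[j]}$ has exponent at least $s-\frac12$, with equality only for $\delta_{s-1/2}^k$. By Lemmas 3.1 and 2.1, it therefore suffices to find $X$ with $m(\Lambda\rtimes X,\sigma)\neq0$.

Let $s\ge\frac32$. Since $\phi_\pi(\delta,s-1)\ge k$, fact (G1) lets us write $I(\pi)\cong\delta_s^k\times\delta_{s-1}^k\rtimes X$. This maps onto $\Lambda\rtimes X$, which must then have $\pi$ as a quotient.

Let $s=1$. If $\delta$ is not self-dual, Lemma 5.1(a) applies directly. If $\delta$ is self-dual, (A) and Lemma 5.2 let us replace $\pi$ by a representation with parameter $\phi_\pi+2\delta$ that still pairs with $\sigma$. After $k$ such steps, Lemma 5.1(a) applies. ∎

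Now assume that $m(\pi,\sigma)\neq0$ in Theorem A. By (S), this is the GGP pair.

Let $\pi_{\le s}$ be the Langlands quotient obtained by deleting the factors of exponent $>s$ from $I(\pi)$. Its parameter is again of Arthur type. Applying (R) in decreasing order of exponents gives
$$m(\pi_{\le s},\sigma_{\le s-1/2})\ne0\qquad(s\in\tfrac12\mathbb Z_{>0}). \tag{4}$$
Lemma 6.1 now gives condition 1.

Replace $(\pi,\sigma)$ by $(\pi_{\le1},\sigma_{\le1/2})$, and let $\delta\in\mathcal E$. By Lemma 6.1, $\delta$ has good parity and $\phi(\delta,0)=\phi(\delta,1)=:k$.

By (A), some summand of $\delta\rtimes\pi$ pairs with $\sigma$. Lemma 6.1 excludes the parameter $\phi+2\delta$, so Lemma 5.1(b) gives $m(\pi^\sharp,\sigma)\ne0$. The parameter $\phi^\sharp$ of $\pi^\sharp$ is attached to
$$M^\sharp=M-\delta\boxtimes S_3+\delta\boxtimes S_1+(\delta^++\delta^-)\boxtimes S_2 .$$
It satisfies $\phi^\sharp(\delta,1)=k-1$ and $\phi^\sharp(\delta,0)=k$. So Lemma 6.1 gives $k-1\le\phi'(\delta,\frac12)$, which proves condition 2.

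This operation changes neither the tempered part nor the other multiplicities at exponent 1. Perform it once for each element of $\mathcal E$. The resulting representation pairs with $\sigma$, and its multiplicities at exponent $\frac12$ are the left sides of condition 3. Apply (4) to it with $s=\frac12$. Proposition 4.2 then gives condition 3.

Thus $\phi\prec\phi'$, and by symmetry $\phi'\prec\phi$.

### Sufficiency

By (S), it suffices to prove the following statement and apply it on both sides.

**Proposition 6.2.** *If $\phi\prec\phi'$, then the GGP pair satisfies $m(\pi,I(\sigma))\neq0$.*

*Proof.* Delete from $I(\pi)$ all factors of exponent $\ge1$, except the $\delta_1$ with $\delta\in\mathcal E$. Delete from $I(\sigma)$ all general linear factors, except the $\delta_{1/2}$ with $\delta\in\mathcal E$. The new parameters are of Arthur type and still satisfy $\prec$.

It is enough to treat this smaller pair, because the deleted factors can be restored successively for $s=1,\frac32,\dots$. Indeed, let $\tau\nu^s$ be the product of the deleted factors of $I(\pi)$ of exponent $s$. The deleted factors of $I(\sigma)$ of exponent $s-\frac12$ then have the form $(\tau'\times\tau)\nu^{s-1/2}$. Rule (C) restores $\tau$ on both sides, and (A) restores $\tau'$.

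For the smaller pair we use induction on $\sum_\delta\phi(\delta,1)$. If $\mathcal E$ is empty, apply Proposition 4.2.

Otherwise choose $\delta\in\mathcal E$ and put $k=\phi(\delta,1)$. One of $\phi(\delta,1)$ and $\phi'(\delta,\frac12)$ is odd, so $\delta$ has good parity for $\phi$.

*Case $k=1$.* We have $\phi^\sharp\prec\phi'$, so $m(\pi^\sharp,I(\sigma))\ne0$ by induction.

By (3), $\pi^\sharp$ is a quotient of $\delta\rtimes X$ for some constituent $X$ of $\delta_1\rtimes\pi^\flat$, and $e(X)\le1$. Since $\phi^\sharp(\delta,0)=1$, we cannot have $\phi^\sharp=\phi_X+2\delta$. Lemma 5.1(b) gives $X^\sharp=\pi^\sharp$, so $X=\pi$. Hence $m(\delta\rtimes\pi,I(\sigma))\neq0$.

Here $e(\sigma)\le\frac12$ and $\delta_{1/2}\not\subset\phi'$. By Lemma 2.1, only the last term in Lemma 3.1 can be nonzero. Therefore $m(\pi,I(\sigma))\ne0$.

*Case $k\ge2$.* By (S), it suffices to construct any pair with parameters $\phi,\phi'$ and $m(\pi,I(\sigma))\neq0$. Put $\bar M=M-2\delta\boxtimes S_3$ and
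$$\bar N=\begin{cases}N-2\delta\boxtimes S_2&k\ge3,\\ N-\delta\boxtimes S_2-(\delta^++\delta^-)\boxtimes S_1&k=2.\end{cases}$$
Conditions 2 and 3 show that these are A-parameters to which the induction hypothesis applies. So their GGP pair satisfies $m(\bar\pi,I(\bar\sigma))\ne0$.

By (R), exactly one summand of $\delta\rtimes\bar\pi_0$ pairs with $\bar\sigma_0$. If $k\geq3$, it is the only summand, and we call it $\pi_0$. If $k=2$, there are two summands, and we let $\pi_0$ be the one that does not pair with $\bar\sigma_0$.

Let $\pi$ be the Langlands constituent of $u_3(\delta)\rtimes\bar\pi$ with tempered part $\pi_0$. It has parameter $\phi$, and Lemma 3.4 gives
$$m(\pi,u_2(\delta)\rtimes I(\bar\sigma))\ne0.$$
Write $I(\bar\sigma)=\tau\nu^{1/2}\rtimes\bar\sigma_0$, and commute $u_2(\delta)$ past $\tau\nu^{1/2}$ by (G2). We obtain a constituent $Z$ of $\delta_{-1/2}\rtimes\bar\sigma_0$ with
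$$m(\pi,\tau\nu^{1/2}\times\delta_{1/2}\rtimes Z)\neq0 .$$
The second argument is a quotient of a standard module $I(\sigma)$ with $\sigma_0=Z_0$. Hence $m(\pi,I(\sigma))\neq0$ and $m(\pi_0,Z_0)\neq0$.

By Lemma 2.2, either $Z$ is the Langlands quotient of $\delta_{1/2}\rtimes\bar\sigma_0$, or $Z$ is tempered with parameter $\phi_{\bar\sigma_0}+\delta^++\delta^-$. For $k\ge3$, Lemma 3.3 excludes the second possibility. For $k=2$, the choice of $\pi_0$ excludes the first. In both cases $\phi_\sigma=\phi'$. ∎

This proves Theorem A.

## 7. The see-saw: proof of Theorem B

Let $W$ be symplectic or skew-Hermitian of dimension $n$. Let $\pi$ and $\sigma$ be irreducible representations of $\mathrm{Sp}(W)$ and $\mathrm{Mp}(W)$, with $\sigma$ genuine, or let both be irreducible representations of $\mathrm U(W)$. With $\omega$ the Weil representation attached to $(L,W)$, put
$$m_{FJ}(\pi,\sigma)=\dim\operatorname{Hom}_{G(W)}(\sigma\otimes\omega,\pi).$$

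Let $V'$ be quadratic of dimension $n+1$ and trivial discriminant, or Hermitian of dimension $n$. Put $V=V'\oplus L$. We use the splitting characters $\chi_V,\chi_{V'},\chi_W$ of [AG], chosen compatibly with $\omega$. The character $\mu=\chi_V\chi_{V'}^{-1}$ depends only on the data defining $\omega$. The parameters in Theorem B are
$$\phi=\phi_\pi,\qquad\phi'=\phi_\sigma\otimes\mu .$$

Higher corank reduces to this setting by [GGP12, Theorem 16.1]. That theorem preserves the multiplicity when the smaller representation is induced with a unitary supercuspidal representation in general position. This affects neither $\prec$ nor the root number recipe.

Let $V_r,V_r'$ be obtained from $V,V'$ by adding $r$ hyperbolic planes, and call $r$ the *level* of a lift. For representations of smaller groups, level 0 likewise means the lift of equal or almost equal rank. We state the following facts for $\pi$; they hold equally for $\sigma$.

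**(θ1)** [AG, Proposition 5.2] Let $\pi$ be a quotient of $\tau\rtimes\pi_0$, where $\tau$ is a product of factors $\delta_s$ with $s\ge0$. Then $\Theta_{V_r}(\pi)$ is a quotient of $\tau\chi_V^{-1}\chi_W\rtimes\Theta(\pi_0)$, where the last lift is taken at the same level $r\ge0$.

**(θ2)** [AG, Theorem 4.3] Suppose that a tempered $\pi_0$ has a nonzero small lift $\Pi_0$ at level 0. Then $\Pi_0$ is tempered with parameter $\phi_{\pi_0}\chi_V^{-1}\chi_W+\chi_W$. The small lift at level $r$ is the Langlands quotient of $\chi_W\nu^r\times\dots\times\chi_W\nu\rtimes\Pi_0$. For $\sigma_0$, omit the summand $\chi_W$ and use the exponents $r-\frac12,\dots,\frac12$.

**(θ3)** [CZ, Theorem 6.1] For fixed irreducible $\pi$ and all large $r$, the big lift $\Theta_{V_r}(\pi)$ is irreducible.

We also use Howe duality and the conservation relation [SZ].

**Lemma 7.1.** *For large $r$, we have $m_{FJ}(\pi,\sigma)=m(\Theta_{V_r}(\pi),\Theta_{V'_r}(\sigma))$.*

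*Proof.* For irreducible $\Sigma$, the see-saw identity is
$$\operatorname{Hom}_{G(V_r')}(\Theta_{V_r}(\pi),\Sigma)\cong\operatorname{Hom}_{G(W)}(\Theta_W(\Sigma)\otimes\omega,\pi). \tag{5}$$
Take $\Sigma=\Theta_{V'_r}(\sigma)$, which is irreducible by (θ3). It suffices to show that $\Theta_W(\Sigma)=\sigma$. We use the standard stable range argument of Howe and J.-S. Li.

Choose an isotropic subspace $X\subset V'_r$ and a linear isomorphism $x_0:X\to W$. Let $U$ be the unipotent radical of the stabilizer of $X$. Pulling back the form of $W$ along $x_0$ defines a nondegenerate character of the centre of $U$. Take coinvariants for this character, and then the multiplicity space of the corresponding Heisenberg representation of $U$. This defines an exact functor $J$.

In the mixed model, taking these coinvariants restricts functions on $\operatorname{Hom}(X,W)$ to the free orbit $G(W)x_0$. So $J$ sends the Weil representation of $(V'_r,W)$ to the two-sided regular representation of $G(W)$, genuine in the metaplectic case. Consequently $J(\Sigma)=\sigma^\vee$, and $\sigma^\vee\boxtimes\Theta_W(\Sigma)$ is a nonzero quotient of the regular representation. This forces $\Theta_W(\Sigma)=\sigma$. ∎

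Call $V'$ *good* for $(\pi,\sigma)$ if $\pi_0$ and $\sigma_0$ have nonzero lifts at level 0 in the towers of $V$ and $V'$.

**Lemma 7.2.** *If $m_{FJ}(\pi,\sigma)\ne0$, then a good $V'$ exists. If $V'$ is good and $r$ is large, the lifts of $\pi,\sigma$ at level $r$ have as tempered parts the level 0 lifts of $\pi_0,\sigma_0$. After a common twist by a self-dual character, their L-parameters are attached to*
$$M+\chi_V\boxtimes S_1\boxtimes S_{2r+1},\qquad N+\chi_V\boxtimes S_1\boxtimes S_{2r}. \tag{6}$$

*Proof.* By the conservation relation, we can choose $V'$ with $\theta_{V'}(\sigma)\ne0$. Identity (5) at level 0, applied to this lift, gives $\Theta_V(\pi)\ne0$. By (θ1), $V'$ is good.

Now let $V'$ be good. By (θ1)–(θ3), the lift of $\pi$ is a quotient of $\tilde\tau\times\kappa_1\rtimes\Pi_0$. Here $\tilde\tau$ is the twisted general linear part of $I(\pi)$, and $\kappa_x$ is the one-dimensional quotient of $\chi_W\nu^r\times\dots\times\chi_W\nu^x$.

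The product $\kappa_x\times\delta_s$ is irreducible unless the two segments are juxtaposed [BLM]. For large $r$, it is therefore irreducible for every factor $\delta_s$ of $\tilde\tau$ with $s>x-1$.

Form the standard module whose factors are those of $\tilde\tau$ and the characters $\chi_W\nu^x$, putting the character first when exponents tie. Reading from left to right, merge each character into $\kappa_x$, and move $\kappa_x$ past the following factors of exponent $>x-1$. This exhibits $\tilde\tau\times\kappa_1\rtimes\Pi_0$ as a quotient of that standard module, and so identifies the lift. The argument for $\sigma$ is the same. ∎

Passing from $(M,N)$ to (6), with $r$ large, preserves both relations $\prec$. Indeed, all the differences of multiplicities occurring in the definition are unchanged, except for one inequality at $s=r+\frac12$, which holds both before and after.

Let $(\pi,\sigma)$ be the Fourier–Jacobi GGP pair. Replace the general linear parts of its standard modules by products of unitary characters in general position. This gives a tempered pair on $W$ with the GGP character, and that pair is distinguished by [GI, At].

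Apply Lemmas 7.1 and 7.2 to the tempered pair. By (θ1), we obtain a $V'$ that is good for $(\pi,\sigma)$. By (S) and (R), the level 0 lifts of $\pi_0,\sigma_0$ have a Bessel model. Therefore the high lifts of $\pi,\sigma$ form the Bessel GGP pair for (6). Lemma 7.1 and Theorem A now give
$$m_{FJ}(\pi,\sigma)\ne0\iff\phi\prec\phi'\text{ and }\phi'\prec\phi .$$

Finally, take any distinguished pair in the same Vogan packets, on a space $W_1$. By Lemmas 7.1 and 7.2, its high lifts also form the Bessel GGP pair for (6). So they agree with the preceding lifts, up to a twist by $\det$ in the orthogonal case. For large $r$, the conservation relation excludes both $W_1\not\cong W$ and the twist by $\det$. Howe duality then identifies the pair with $(\pi,\sigma)$. ∎

## 8. Proof of Theorem C

Let $E=F$, let $\chi$ be a nontrivial quadratic character, and write $[a,b]=1\boxtimes S_a\boxtimes S_b$. Take
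$$M=[2,3]+\chi[2,1],\qquad N=[1,3]+[3,1]+\chi[1,1]+\chi[3,1].$$
Then $M$ is symplectic of dimension 8, and $N$ is orthogonal of dimension 10 with trivial determinant. The tempered parts of the L-parameters are
$$\phi_0=(1+\chi)\boxtimes S_2,\qquad\phi'_0=(1+\chi)\boxtimes(S_1+S_3).$$
We have $\phi\prec\phi'$ with $\mathcal E=\{1\boxtimes S_2\}$, and $\phi'\prec\phi$ with $\mathcal E=\{1\boxtimes S_1\}$. By Theorem A, the GGP pair $(\pi,\sigma)$ is distinguished. This instance uses only the case $k=1$ of Proposition 6.2 and the last paragraph of the proof of Proposition 4.2, so it does not depend on (U).

By (1), $\epsilon(\phi_0\otimes\phi_0')=(-1)^2=1$, so both groups are split. Both representations remain irreducible on the special orthogonal groups. For $\sigma$, this holds because $\phi'_0$ has an orthogonal summand of odd dimension.

Again by (1), the character of $\sigma_0$ takes opposite values on $S_1$ and $S_3$, and also on $\chi\boxtimes S_1$ and $\chi\boxtimes S_3$. By Mœglin's results [X1, §3], $\sigma_0$ is supercuspidal, and $\nu^s\rtimes\sigma_0$ reduces for real $s$ only at $s=\pm2$. Hence
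$$\sigma\cong\nu\rtimes\sigma_0\cong\nu^{-1}\rtimes\sigma_0,\qquad \pi\hookrightarrow\nu^{-1/2}\times\nu^{-3/2}\rtimes\pi_0. \tag{7}$$

Suppose that $\pi$ and $\sigma$ lie in the A-packets of $M'$ and $N'$. By their infinitesimal characters, the parts $M'_1$ and $N'_1$ on which $W_F$ acts trivially both have dimension 6.

We use Mœglin's constraints on the Jacquet modules of members of an A-packet [X2, Proposition 8.3]:

* If $\nu^x$ occurs as a first exponent, the parameter contains some $[a,b]$ with $a-b=2x$.
* If $(\nu^{-1/2},\nu^{-3/2})$ occurs as the first two exponents, the parameter contains some $[a,b]$ with $b>a$ and $a+b\ge5$.

By (7) and the dimension count,
$$N'_1=[3,1]+[1,3],\qquad M'_1=[2,3]\quad\text{or}\quad M'_1=[1,2]+[1,4].$$
In the first case, relevance would require $[2,2]$ or $[2,4]$ in $N'_1$. In the second, it would require two summands of the form $[1,b]$ in $N'_1$. Neither holds. So this distinguished pair, although it lies in the A-packets of $(M,N)$, lies in no relevant pair of A-packets. ∎

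## References

[AAG] A. Aizenbud, N. Avni, D. Gourevitch, *Spherical pairs over close local fields*, Comment. Math. Helv. 87 (2012).

[Ar] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61 (2013).

[At] H. Atobe, *The local theta correspondence and the local Gan–Gross–Prasad conjecture for the symplectic-metaplectic case*, Math. Ann. 371 (2018).

[AG] H. Atobe, W. T. Gan, *Local theta correspondence of tempered representations and Langlands parameters*, Invent. Math. 210 (2017); arXiv:1602.01299.

[BLM] I. Badulescu, E. Lapid, A. Mínguez, *Une condition suffisante pour l'irréductibilité d'une induite parabolique de GL(m,D)*, Ann. Inst. Fourier 63 (2013).

[BP] R. Beuzart-Plessis, *Endoscopie et conjecture locale raffinée de Gan–Gross–Prasad pour les groupes unitaires*, Compos. Math. 151 (2015).

[Ch] K. Y. Chan, *Restriction for general linear groups: the local non-tempered Gan–Gross–Prasad conjecture (non-Archimedean case)*, J. reine angew. Math. 783 (2022).

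[CCW] R. Chen, J. Q. Chong, C. Wang, *Non-tempered Gan–Gross–Prasad conjecture for classical groups: the Bessel case*, arXiv:2611.20494.

[CCZ] C. Chen, R. Chen, J. Zou, *Fourier–Jacobi models for real symplectic-metaplectic groups: the basic case*, arXiv:2601.09062.

[CZ] R. Chen, J. Zou, *Big theta equals small theta generically*, arXiv:2309.06343.

[GGP12] W. T. Gan, B. Gross, D. Prasad, *Symplectic local root numbers, central critical L-values, and restriction problems in the representation theory of classical groups*, Astérisque 346 (2012).

[GGP20] W. T. Gan, B. Gross, D. Prasad, *Branching laws for classical groups: the non-tempered case*, Compos. Math. 156 (2020).

[GI] W. T. Gan, A. Ichino, *The Gross–Prasad conjecture and local theta correspondence*, Invent. Math. 206 (2016).

[Gu] M. Gurevich, *On restriction of unitarizable representations of general linear groups and the non-generic local Gan–Gross–Prasad conjecture*, J. Eur. Math. Soc. 24 (2022).

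[Ha] J. Haan, *The local Gan–Gross–Prasad conjecture for U(3)×U(2): the non-generic case*, J. Number Theory 165 (2016).

[HK] J. Haan, S. Kwon, *Special periods and some non-tempered cases of the Gan–Gross–Prasad conjecture*, arXiv:2605.04389.

[KMSW] T. Kaletha, A. Mínguez, S. W. Shin, P.-J. White, *Endoscopic classification of representations: inner forms of unitary groups*, preprint (2014).

[LM] E. Lapid, A. Mínguez, *On a determinantal formula of Tadić*, Amer. J. Math. 136 (2014).

[Mok] C. P. Mok, *Endoscopic classification of representations of quasi-split unitary groups*, Mem. AMS 235 (2015).

[Mou] A. Moussaoui, *Centre de Bernstein dual pour les groupes classiques*, Represent. Theory 21 (2017).

[MR] C. Mœglin, D. Renard, *Sur les paquets d'Arthur des groupes classiques et unitaires non quasi-déployés*, Lecture Notes in Math. 2221 (2018).

[MW89] C. Mœglin, J.-L. Waldspurger, *Le spectre résiduel de GL(n)*, Ann. Sci. ENS 22 (1989).

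[MW12] C. Mœglin, J.-L. Waldspurger, *La conjecture locale de Gross–Prasad pour les groupes spéciaux orthogonaux: le cas général*, Astérisque 347 (2012).

[SZ] B. Sun, C.-B. Zhu, *Conservation relations for local theta correspondence*, J. Amer. Math. Soc. 28 (2015).

[Ta] M. Tadić, *On reducibility and unitarizability for classical p-adic groups, some general results*, Canad. J. Math. 61 (2009).

[Wa] J.-L. Waldspurger, *La conjecture locale de Gross–Prasad pour les représentations tempérées des groupes spéciaux orthogonaux*, Astérisque 347 (2012).

[X1] B. Xu, *On the cuspidal support of discrete series for p-adic quasisplit Sp(N) and SO(N)*, Manuscripta Math. 154 (2017).

[X2] B. Xu, *On Mœglin's parametrization of Arthur packets for p-adic quasisplit Sp(N) and SO(N)*, Canad. J. Math. 69 (2017).

[Z] A. Zelevinsky, *Induced representations of reductive p-adic groups II*, Ann. Sci. ENS 13 (1980).
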